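\documentclass[11pt,reqno]{amsproc}

\title[The inviscid limit beyond the Prandtl singularity]{The inviscid limit of von K\'arm\'an flows\\ beyond the Prandtl singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{times}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\AAA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\LL{{\mathcal L}}
\def\eps{{\varepsilon}}
\def\E{{\rm E}}
\def\PP{{\rm P}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We determine the vanishing viscosity limit, past the blow-up time of the Prandtl equations, for Navier-Stokes flows of von K\'arm\'an type between two fixed no-slip plates. These are exact unforced solutions, of infinite energy. For an open set of smooth, viscosity-independent data, the Prandtl layer blows up at a finite time $T_*$, while the Euler solution is global. We prove that the limit exists at every time $t\neq T_*$. Before $T_*$ it is the smooth Euler solution. After $T_*$ it is an explicit self-similar Euler flow without swirl, whose profile is a cycloid, and which depends on the datum only through $T_*$. The transition is a burst of amplitude $\nu^{-1/3}$, with non-vanishing dissipation in a wall layer of thickness $\nu^{2/3}$.
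\end{abstract}

\maketitle

\section{Introduction}
Let $u^\nu$ solve the 3D Navier-Stokes equations
\begin{align}
&\partial_t u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu, \qquad \nabla\cdot u^\nu=0, \label{eq:NS:1}\\
&u^\nu|_{z=0}=u^\nu|_{z=2}=0 \label{eq:NS:2}
\end{align}
in the slab $\{(x_h,z)\colon x_h\in\RR^2,\ 0<z<2\}$. A flow of von K\'arm\'an type~\cite{Karman21} has the form
\begin{align}
u=\big(-a(z,t)\,x_h+\Omega(z,t)\,x_h^\perp,\ w(z,t)\big),\qquad p=\tfrac12\Pi(t)|x_h|^2+p_0(z,t).
\label{eq:ansatz}
\end{align}
We work with flows that are symmetric about the midplane $z=1$. In terms of $\zeta=a+i\Omega$, which is even about $z=1$, the system \eqref{eq:NS:1}--\eqref{eq:NS:2} is equivalent to
\begin{align}
&\zeta_t+w\zeta_z-\nu\zeta_{zz}=\zeta^2+\Pi(t),\qquad w=2\int_0^z\re\zeta, \label{eq:VK:1}\\
&\zeta(0,t)=0,\qquad \zeta_z(1,t)=0,\qquad w(1,t)=0. \label{eq:VK:2}
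\end{align}
The real function $\Pi$ is determined by the last condition, and the vertical momentum equation defines $p_0$. The initial datum does not depend on $\nu$, and belongs to
\begin{align*}
\AAA=\Big\{\zeta_0\in C_c^\infty((0,2);{\mathbb C})\colon \zeta_0(2-z)=\zeta_0(z),\ \int_0^1\re\zeta_0=0\Big\}.
\end{align*}

Setting $\nu=0$ and dropping the condition $\zeta(0,t)=0$ gives the Euler equations. Their solution $(\zeta^\E,\Pi^\E)$ is smooth and uniformly Lipschitz in $z$ for all $t\geq 0$, and near the wall it equals a real function $A^\E(t)$ (see Section~\ref{sec:Euler}). The associated Prandtl layer, in the variable $y=z/\sqrt\nu$, solves
\begin{align}
\begin{split}
&a^\PP_t+2\Big(\int_0^y a^\PP\Big)a^\PP_y-a^\PP_{yy}=(a^\PP)^2+\Pi^\E(t),\\
&a^\PP|_{t=0}=0,\qquad a^\PP|_{y=0}=0,\qquad a^\PP|_{y=\infty}=A^\E(t).
\end{split}
\label{eq:Prandtl}
\end{align}
We denote its lifespan by $T_*$. The question addressed in this paper is whether $u^\nu$ has a limit at times $t>T_*$, and what this limit is. The answer is given in Theorems~\ref{thm:main}, \ref{thm:burst}, and \ref{thm:open}. Physically, the fluid of the boundary layer converges on the axis, fills the whole gap between the plates, and expels the rest of the fluid to infinity.

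\subsection{Known results on the inviscid limit and on Prandtl singularities}
For finite energy flows, Kato~\cite{Kato84} showed that convergence to a smooth Euler solution is equivalent to the vanishing of the dissipation in a layer of thickness $O(\nu)$. Convergence is known for a short time if the datum is analytic~\cite{SC98} or has vorticity supported away from the wall~\cite{Maekawa14}, and on all finite time intervals for symmetric flows whose layer never detaches~\cite{GKLMN19}. In each of these cases the Prandtl solution is regular on the time interval considered. For general data the distance to the Euler solution is bounded in~\cite{VY23}, while the instabilities of~\cite{GN19} invalidate the Prandtl expansion in $L^\infty$ without affecting the limit in $L^2$.

That the Prandtl solution may blow up was discovered numerically in~\cite{vDS80}, and proven in~\cite{EE97,KVW17} by restricting the equations to an axis of symmetry. A stable cosine blow-up profile for the restricted planar equation is obtained in~\cite{CGIM22}. The same profile was found earlier, by maximum principle methods, for a related free boundary problem~\cite{GV99}. For flows of the type \eqref{eq:ansatz}, the breakdown of the layer on a counter-rotating disk was studied numerically and formally in~\cite{BS77}; see also the computations in~\cite{HP99} for planar similarity flows between oscillating walls.

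What the Navier-Stokes solutions converge to after the singular time is an open problem, and the numerical evidence is divided. The planar simulations of~\cite{NWKFS18} indicate anomalous dissipation and a limit that differs from the smooth Euler solution. Those of~\cite{CB26} indicate that convergence survives the singularity. A rigorous anomaly at a boundary, for the energy or the enstrophy, was recently established in~\cite{BBT26} for a hydrostatic model with only horizontal viscosity. We do not know of a published result which identifies the limit of Navier-Stokes solutions after the blow-up of their Prandtl layer.

\subsection{Results}
We say that the datum $\zeta_0\in\AAA$ has a \emph{non-degenerate eruption} if $T_*<\infty$ and there is a function $H^\PP(t)$, bounded above and below by positive constants, with the following property. For each $\lambda\in(0,1)$, the set
\begin{align*}
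\Sigma_\lambda(t)=\{y\colon a^\PP(y,t)\geq\lambda\max a^\PP(\cdot,t)\}
\end{align*}
is an interval when $t$ is near $T_*$, and
\begin{align}
\lim_{t\uparrow T_*}\ \sup_{\Sigma_\lambda(t)}\big|(a^\PP)^2a^\PP_{yy}+H^\PP(t)\big|=0.
\label{eq:nondeg}
\end{align}
This condition does not involve $\nu$. It describes the blow-up generated by a single quadratic maximum, and we verify it for an open set of data in Theorem~\ref{thm:open}.

Let $\CC$ be the cycloid, defined by
\begin{align}
\CC(z)=1-\cos\varphi,\qquad 2\pi z=\varphi-\sin\varphi .
\label{eq:cycloid}
\end{align}
It is even, $1$-periodic, and H\"older continuous with exponent $2/3$.

\begin{theorem}\label{thm:main}
Assume that $\zeta_0\in\AAA$ has a non-degenerate eruption, and let $T>T_*$. For all small $\nu$, the solution $\zeta^\nu$ of \eqref{eq:VK:1}--\eqref{eq:VK:2} exists on $[0,T]$, and
\begin{align}
\lim_{\nu\to0}\zeta^\nu(z,t)=
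\begin{cases}
\zeta^\E(z,t), & t<T_*,\\[4pt]
\dfrac{\CC(z)-3/2}{t-T_*}, & t>T_*.
\end{cases}
\label{eq:limit}
\end{align}
For $t$ in a compact subset of $[0,T]\setminus\{T_*\}$, the functions $\zeta^\nu$ are uniformly bounded, and the convergence is uniform away from the plates. In particular, $u^\nu(t)$ converges in $L^2$ of every bounded part of the slab, for each $t\neq T_*$.
\end{theorem}

\begin{remark}
For $t>T_*$ the limit is an Euler flow without swirl. One checks directly that it solves \eqref{eq:VK:1} for $0<z<1$, with $\nu=0$ and
\begin{align*}
w=-\frac{(1-\cos\varphi)\sin\varphi}{2\pi(t-T_*)},\qquad \Pi=-\frac{3}{4(t-T_*)^2}.
\end{align*}
Its profile has cusps at the plates and at the midplane, so it differs from $\zeta^\E$ at every time $t>T_*$.
\end{remark}

The next result describes the transition between the two regimes in \eqref{eq:limit}.

\begin{theorem}\label{thm:burst}
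Under the assumptions of Theorem~\ref{thm:main} there are constants $c,C>0$, depending only on $\zeta_0$, such that for every $\gamma\in(0,T_*)$ and all sufficiently small $\nu$ we have
\begin{align}
c\,\nu^{-1/3}\leq \sup_{0\leq t\leq T}\|\zeta^\nu(t)\|_{L^\infty}\leq C\nu^{-1/3}
\label{eq:burst}
\end{align}
and
\begin{align}
\nu\int_{T_*-\gamma}^{T_*+\gamma}\!\int_{\{|x_h|\leq1,\ 0<z\leq C\nu^{2/3}\}}|\nabla u^\nu|^2\,dx_h\,dz\,dt\geq c.
\label{eq:anomaly}
\end{align}
\end{theorem}

Finally, we show that the hypothesis of these theorems is met.

\begin{theorem}\label{thm:open}
There is a non-empty subset of $\AAA$, open with respect to the uniform norm, all of whose elements have a non-degenerate eruption.
\end{theorem}

\begin{remark}
The swirl is needed to trigger the eruption. Indeed, $\Pi^\E=\int_0^1\big((\Omega^\E)^2-3(a^\E)^2\big)$. If $\zeta_0$ is real, then $\Pi^\E\leq 0$, the maximum principle gives $a^\PP\leq0$, and so $T_*=\infty$. In this case Proposition~\ref{prop:before} gives convergence to $\zeta^\E$ on every finite time interval.
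\end{remark}

\begin{remark}
The linear growth in \eqref{eq:ansatz} is essential, since the mass and the energy of the erupting layer are drawn from $|x_h|=\infty$. Our theorems do not decide the inviscid limit problem for finite energy flows, and they do not cover degenerate eruptions.
\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:setup} we eliminate the pressure, introduce a quantity $H$ which is conserved by the inviscid swirl-free dynamics, and prove convergence for $t<T_*$. Section~\ref{sec:layer} contains the main estimate: $H$ stays almost constant in the erupting layer while its thickness grows from $\sqrt\nu$ to $1$. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:conclusion}. Sections~\ref{sec:burst} and~\ref{sec:open} contain the proofs of Theorems~\ref{thm:burst} and~\ref{thm:open}.

\section{Setup of the Proof of Theorem~\ref{thm:main}}
\label{sec:setup}

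We write $\delta=\sqrt\nu$, and fix $z_0>0$ such that $\zeta_0=0$ on $[0,z_0]$.

After projecting in $L^2(0,1)$ onto $\{\int\re\zeta=0\}$, the problem \eqref{eq:VK:1}--\eqref{eq:VK:2} is a semilinear parabolic equation. Its linear part is self-adjoint, with form domain $\{\zeta\in H^1\colon\zeta(0)=0,\ \int\re\zeta=0\}$. The nonlinearity is quadratic, and is bounded in $L^2$ by $C\|\zeta\|_{L^\infty}\|\zeta\|_{H^1}$. Hence there is a unique local solution, which is smooth for $t>0$, and which continues as long as it is bounded.

\subsection{Elimination of the pressure}
We use the Riccati structure of \eqref{eq:VK:1}, as was done for inviscid flows in~\cite{CISY89,Constantin00,SS13}. Let $A$ solve $dA/dt=A^2+\Pi$ with $A(0)=0$. Then $b=\zeta-A$ obeys
\begin{align}
b_t+wb_z-\nu b_{zz}=b^2+2Ab,\qquad b(0,t)=\int_0^1\re b=-A .
\label{eq:b}
\end{align}
Define
\begin{align}
\Lambda=\exp\Big(-2\int_0^tA\Big),\qquad \eta=\int_0^t\frac{dt}{\Lambda},\qquad Y=\frac{\Lambda z}{\delta},\qquad B=\Lambda b=F+iS,
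\label{eq:variables}
\end{align}
with $F$ and $S$ real. From now on a prime on a function of time denotes $d/d\eta$. The chain rule gives
\begin{align}
\LL B=B^2,\qquad \LL=\partial_\eta+W\partial_Y-\mu\,\partial_Y^2,\qquad W=2\int_0^YF,\qquad \mu=\Lambda^3,
\label{eq:B}
\end{align}
for $0<Y<\ell:=\Lambda/\delta$. Moreover,
\begin{align}
\beta:=B|_{Y=0}=\frac1\ell\int_0^\ell F\,dY=\frac{\Lambda'}{2\Lambda},\qquad \zeta=\frac{B-\beta}{\Lambda},\qquad z=\frac Y\ell.
\label{eq:beta}
\end{align}
Both $Y=0$ and $Y=\ell$ are trajectories of $W$, and $B$ and $\LL$ are invariant under reflection about $Y=\ell$.

Let $g=F_Y$ and $h=F_{YY}$. Since $\partial_Y\LL=(\LL+2F)\partial_Y$, we have
\begin{align}
&\LL F=F^2-S^2,\qquad \LL S=2FS,\qquad \LL|B|\leq|B|^2, \label{eq:FS}\\
&\LL g=-(S^2)_Y,\qquad \LL h=-2Fh-(S^2)_{YY}. \label{eq:gh}
\end{align}
The central quantity of the proof is $H=-F^2h$. Where $F\neq0$, it satisfies
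\begin{align}
\LL H+4\mu\frac gF H_Y=6\mu\frac{g^2}{F^2}H+2FS^2h+F^2(S^2)_{YY}.
\label{eq:H}
\end{align}

\subsection{The Euler flow}
\label{sec:Euler}
When $\nu=0$ we have $A=A^\E$, and $B'=B^2$ along the trajectories $X(\xi,t)$ of $w$. The function $J=\Lambda\,\partial_\xi X$ obeys $J'=2FJ$. Therefore
\begin{align}
B=\frac{\zeta_0}{1-\eta\zeta_0},\qquad J=|1-\eta\zeta_0|^{-2},\qquad \Lambda^\E(\eta)=\int_0^1\frac{d\xi}{|1-\eta\zeta_0(\xi)|^2}.
\label{eq:Euler}
\end{align}
Conversely, these formulas define a smooth solution as long as $1-\eta\zeta_0$ does not vanish. If it first vanishes at $\eta=\eta_\E$, then $\Lambda^\E\geq c/(\eta_\E-\eta)$. If it never vanishes, we use $\Lambda^\E\geq z_0$. In both cases $t=\int\Lambda^\E d\eta$ ranges over $[0,\infty)$, so the solution is global. Also, $|\zeta^\E_z|=|\partial_\xi B|/J=|\partial_\xi\zeta_0|$ along trajectories, a conservation law exploited in~\cite{HouLi08}. On any finite time interval, $b^\E=\zeta^\E-A^\E$ vanishes in a fixed neighborhood of the wall.

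\subsection{The Prandtl layer}
\label{sec:Prandtl}
Set $b^\PP=a^\PP-A^\E$. In the variables $Y=\Lambda^\E y$ and $B=\Lambda^\E b^\PP$, the problem \eqref{eq:Prandtl} becomes
\begin{align}
\LL B=B^2\quad\mbox{for } Y>0,\qquad B|_{\eta=0}=0,\qquad B|_{Y=0}=\beta,\qquad B|_{Y=\infty}=0.
\label{eq:P}
\end{align}
Here $B$ is real, and $\mu=\Lambda^3$ and $\beta=\Lambda'/(2\Lambda)$ are prescribed by $\Lambda=\Lambda^\E$.

Problem \eqref{eq:P} makes sense for any smooth positive $\Lambda$ with $\Lambda(0)=1$ and $\Lambda'(0)=0$. It is solved locally by iteration around the caloric lift of $\beta$, that is, the solution of $(\partial_\eta-\mu\partial_Y^2)B=0$ with the same data (cf.\ the corrector in~\cite{CEIV17}). The contraction principle applies in the norm $\sup e^Y(|B|+|B_Y|)$. For $\eta>0$ the solution is smooth, its derivatives decay exponentially, and they depend continuously on $\Lambda\in C^\infty$. If $|B|\leq C$ on a finite time interval, then $|W|\leq CY$, and comparison with $Ce^{C\eta}\exp(-Ye^{-C\eta})$ shows that $W$ is bounded. Linear estimates then control the norm above. Thus the solution continues as long as it is bounded.

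Let $\eta_*$ be the lifespan, and suppose that $\Lambda$ is smooth and positive on $[0,\eta_*]$, with $\eta_*<\infty$. Fix $\eta_0\in(0,\eta_*)$. Since $\LL B\geq0$, we have $B\geq-C$. Since $\LL h=-2Bh$, and $\mu h=\beta'-\beta^2$ at the wall, the maximum principle then bounds $h$. Writing $M=\sup_Y B$, we obtain
\begin{align}
B\geq -C,\qquad |h|\leq C,\qquad M'\geq M^2-C\ \ \mbox{a.e.}\qquad\mbox{on }[\eta_0,\eta_*).
\label{eq:P:basic}
\end{align}
The constant depends only on bounds for $\eta_*$, $\|\Lambda^{\pm1}\|_{C^2}$, and $\|B(\eta_0)\|_{C^2}$. In particular, $M$ is increasing near $\eta_*$ and tends to $\infty$.

\subsection{Convergence before the singular time}
\begin{proposition}\label{prop:before}
Let $\zeta_0\in\AAA$ and $t_1<T_*$. For small $\nu$ the solution exists on $[0,t_1]$, and there
\begin{align*}
|A^\nu-A^\E|+\sup_{0\leq z\leq1}\big|\zeta^\nu(z,t)-\zeta^\E(z,t)-b^\PP(z/\delta,t)\big|\leq C(t_1)\,\delta .
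\end{align*}
Moreover, $b^\nu(\delta y,t_1)\to b^\PP(y,t_1)$ in $C^2_{\rm loc}(0,\infty)$.
\end{proposition}

\begin{proof}
Let $\chi(z)$ be a cutoff which equals $1$ near $z=0$, and is supported where $z<1$ and $b^\E=0$. Put
\begin{align*}
\bar b=b^\E+\chi\, b^\PP(z/\delta,t),\qquad \bar w=2\int_0^z(\re\bar b+A^\E).
\end{align*}
The triple $(\bar b,\bar w,A^\E)$ solves the differential equation in \eqref{eq:b} up to an error $O(\delta)$. Indeed, the error vanishes near the wall, and is exponentially small on the rest of the support of $\chi$. Elsewhere it equals $(\bar w-w^\E)b^\E_z-\nu b^\E_{zz}$.

Let $v=b^\nu-\bar b$. By \eqref{eq:b},
\begin{align}
v(0,t)=A^\E-A^\nu=\int_0^1\re v+O(\delta).
\label{eq:v:wall}
\end{align}
We also have $|w-\bar w|\leq4z\|v\|_{L^\infty}$ and $z|\bar b_z|\leq C$. Hence, while $\|v\|_{L^\infty}\leq1$,
\begin{align*}
|v_t+wv_z-\nu v_{zz}|\leq C(\|v\|_{L^\infty}+\delta).
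\end{align*}
The weight $\omega=1+\cosh((1-z)/\delta)/\cosh(1/\delta)$ is even about $z=1$. It satisfies $|w\omega_z|+\nu|\omega_{zz}|\leq C$, $\omega(0)=2$, and $\int_0^1\omega\leq1+\delta$. Take $K$ large. Then $|v|$ cannot first touch $K\delta e^{Kt}\omega$ at an interior point of $(0,2)$, by the last display. It cannot do so at a plate either, by \eqref{eq:v:wall}. This proves the estimate, and with it the existence. The last assertion follows from interior parabolic estimates in the variable $y$.
\end{proof}

\section{The erupting layer}
\label{sec:layer}

In this section $B$ denotes the Navier-Stokes solution, and $\zeta_0$ has a non-degenerate eruption. We choose three parameters in order: first $\lambda>0$ small, then $t_1<T_*$ close to $T_*$, and finally $\nu$ small. The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $\zeta_0$. Further dependence is indicated, as in $C_\lambda$ or $C(t_1)$. By $o(1)$ we mean a quantity which, for fixed $\lambda$, can be made arbitrarily small by the choice of $t_1$ and $\nu$. The symbols $O(M^{-\infty})$ and $O(\delta^\infty)$ denote bounds by every power, with constants that may depend on $\lambda$, and in the second case also on $t_1$.

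\subsection{The bootstrap assumptions}
Let $\eta_1$ be the value of $\eta$ at time $t_1$, let $M_1=\max F(\cdot,\eta_1)$, and let $\Lambda_*$ be the value of $\Lambda^\E$ at time $T_*$. The Euler quantities are bounded up to $T_*$. Thus Proposition~\ref{prop:before}, \eqref{eq:P:basic}, and \eqref{eq:nondeg} with $\lambda/4$ in place of $\lambda$, give the following at $\eta=\eta_1$:
\begin{itemize}
\item[(i)] $1/M_1=o(1)$ and $\Lambda=\Lambda_*+o(1)$, and $|B|\leq2M_1$ at this and all earlier times;
\item[(ii)] $\{F\geq\lambda M_1/2\}$ is a compact subinterval of $(0,C(t_1))$, on which $S=o(1)$ and $H=H_1+o(1)$, for a number $H_1\asymp1$;
\item[(iii)] $|B|\leq2\lambda M_1$ outside $\{F\geq\lambda M_1\}$.
\end{itemize}

We continue $\{F\geq\lambda M_1\}$ to later times as an interval $I(\eta)=[Y_-,Y_+]\subset(0,\ell)$, called the core, with
\begin{align*}
F(Y_\pm,\eta)=\lambda M,\qquad M(\eta)=\max_{I(\eta)}F.
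\end{align*}

\begin{proposition}\label{prop:main}
The solution and the core exist until $M$ reaches the value $\delta^{-5/2}$. Up to that time we have
\begin{align}
&|H-H_1|\leq\lambda H_1\quad\mbox{and}\quad |S|\leq1\quad\mbox{on } I, \label{eq:B1}\\
&|B|\leq\tfrac45M\quad\mbox{on } [0,\ell]\setminus I, \label{eq:B2}\\
&\eps:=\mu M^{-4}\leq M^{-1/2}. \label{eq:B3}
\end{align}
\end{proposition}

These inequalities hold strictly at $\eta_1$. In the rest of the section we assume them, together with $M\leq\delta^{-5/2}$, on a time interval starting at $\eta_1$, and we improve each of them.

\subsection{The shape of the core}
By \eqref{eq:B1}, $F$ is strictly concave on $I$. Evaluating \eqref{eq:FS} at its maximum and using \eqref{eq:B3}, we get
\begin{align}
M'=(1+o(1))M^2,\qquad\mbox{and thus}\qquad \eta-\eta_1\leq 2/M_1.
\label{eq:M}
\end{align}
Integrating $h=-H/F^2$ on either side of the maximum gives
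\begin{align}
g^2=(2+O(\lambda))H_1\Big(\frac1F-\frac1M\Big)\qquad\mbox{on } I.
\label{eq:g}
\end{align}
Write $F=\frac M2(1-\cos\varphi)$, where $\varphi$ increases across $I$ from $O(\lambda^{1/2})$ to $2\pi-O(\lambda^{1/2})$. With $\kappa=\pi/\sqrt{2H_1}$, identity \eqref{eq:g} reads
\begin{align*}
dY=(1+O(\lambda))\,\kappa M^{3/2}\,\frac{1-\cos\varphi}{2\pi}\,d\varphi .
\end{align*}
Consequently,
\begin{align}
&|I|=(1+O(\lambda))\kappa M^{3/2},\qquad \int_IF=\big(\tfrac34+O(\lambda)\big)M|I|, \label{eq:core:1}\\
&F(Y_-+\theta|I|)=\tfrac12M\big(\CC(\theta)+O(\lambda^{2/3})\big),\qquad 0\leq\theta\leq1. \label{eq:core:2}
\end{align}

Next we show that the fluid leaves the core through both ends. Differentiating $F(Y_\pm,\eta)=\lambda M$, we find that at $Y_\pm$
\begin{align*}
g\,(Y_\pm'-W)=\lambda M'-\lambda^2M^2+S^2-\mu h=(\lambda-\lambda^2+o(1))M^2 .
\end{align*}
Since $\mp g(Y_\pm)\asymp(\lambda M)^{-1/2}$ by \eqref{eq:g}, it follows that
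\begin{align}
\pm\big(W(Y_\pm)-Y_\pm'\big)\asymp\lambda^{3/2}M^{5/2}.
\label{eq:outflow}
\end{align}
Set $\rho=\lambda^2$, and define the enlarged cores $I_j$, $1\leq j\leq5$, by
\begin{align*}
s_\pm=\pm(Y-Y_\pm)M^{-3/2},\qquad I_j=\{s_+\leq j\rho\}\cap\{s_-\leq j\rho\}.
\end{align*}
We have
\begin{align}
\LL s_\pm=\pm(W-Y_\pm')M^{-3/2}-\frac{3M'}{2M}s_\pm .
\label{eq:Ls}
\end{align}
Since $|W_Y|\leq2M$ and $\rho\ll\lambda^{3/2}$, we conclude from \eqref{eq:outflow} that
\begin{align}
\LL s_\pm\geq c\lambda^{3/2}M\quad\mbox{where } 0\leq s_\pm\leq5\rho,\qquad |\LL s_\pm|\leq CM\quad\mbox{on } I_5.
\label{eq:collar}
\end{align}
At $\eta_1$, the set $I_5$ lies in the interval of (ii), because there $|g|\leq C(\lambda M)^{-1/2}$. By \eqref{eq:collar}, no trajectory of $W$ can enter $I_5$. Hence $I_5\subset(0,\ell)$ at all times.

\subsection{Bounds outside the core}
We start on the right of the core, and work on the reflected interval $[Y_+,2\ell-Y_+]$. By \eqref{eq:M}, the function $2\lambda M$ is a supersolution of $\LL\psi=\psi^2$. So $|B|\leq2\lambda M$ on this interval, by (iii) and \eqref{eq:FS}. Then \eqref{eq:outflow} and \eqref{eq:Ls} give $\LL s_+\leq M/4$ there, whence
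\begin{align*}
\LL(Me^{-s_+})=\Big(\frac{M'}M-\LL s_+-\eps M\Big)Me^{-s_+}\geq\tfrac12M^2e^{-s_+}.
\end{align*}
Let $\sigma'=\sigma^2$ with $\sigma(\eta_1)=2\lambda M_1$. By \eqref{eq:M} we have $\sigma\leq3\lambda M_1$ and $\int\sigma\,d\eta\leq6\lambda$. If $\tilde s_+$ is the reflection of $s_+$ about $Y=\ell$, then
\begin{align*}
\sigma+2\lambda M(e^{-s_+}+e^{-\tilde s_+})
\end{align*}
is again a supersolution, and therefore it bounds $|B|$. Together with \eqref{eq:outflow}, this shows that $\ell_+=\ell-Y_+$ obeys $|\ell_+'|\leq2\sigma\ell_++C\lambda M^{5/2}$. Integrating,
\begin{align}
\ell_+=(1+O(\lambda))\,\ell_+(\eta_1)+O(\lambda M^{3/2}).
\label{eq:right}
\end{align}

On the left of the core, the wall value $\beta$ becomes comparable to $M$. The following lemma shows that its influence is confined to a thin sublayer.

\begin{lemma}\label{lem:wall}
Let $K\geq2$ and $r>0$ be constants. Assume that $|B|\leq K\lambda M$ on $[0,Y_-]$ at some time. Then, from that time on and as long as $r^2\geq100\,\eps$, we have
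\begin{align*}
|B|\leq M\Big(K\lambda+\frac1{1+x/r}\Big)\quad\mbox{on }[0,Y_-],\qquad\mbox{where } x=YM^{-3/2}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:B2}, on $[0,Y_-]$ we have $\LL|B|\leq\frac45M|B|$ and $\LL x\leq(\frac85-\frac32+o(1))Mx$. The function $\phi=(1+x/r)^{-1}$ satisfies $0\leq-x\phi_x\leq\phi$ and $\phi_{xx}\leq2\phi/r^2$. Thus
\begin{align*}
\LL(M\phi)\geq\Big(1-\frac1{10}-\frac{2\eps}{r^2}-o(1)\Big)M^2\phi\geq\frac45M^2\phi .
\end{align*}
Also $\LL M\geq\frac45M^2$. The claimed bound holds initially, at $Y=0$, and at $Y=Y_-$, so it follows by comparison.
\end{proof}

We apply the lemma from the time $\eta_1$, with $K=2$ and $r=\lambda$. Using \eqref{eq:outflow} and $2\lambda\log(1+x/\lambda)\leq x/4+4\lambda$, we obtain $Y_-'\leq\frac12MY_-+C\lambda M^{5/2}$. Hence $(Y_-/M)'\leq C\lambda M^{3/2}$, and
\begin{align}
Y_-\leq C(t_1)M+C\lambda M^{3/2}.
\label{eq:left}
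\end{align}

Now set
\begin{align*}
Q=\kappa\,\delta M^{3/2}/\Lambda_* .
\end{align*}
Note that $\delta M\leq C\delta^{1/3}(1+Q)$, and that $\delta\ell_+(\eta_1)=\Lambda_*+o(1)$. Since $\Lambda=\delta(Y_-+|I|+\ell_+)$, the estimates \eqref{eq:core:1}, \eqref{eq:right}, and \eqref{eq:left} give
\begin{align}
\Lambda=(1+O(\lambda))\Lambda_*(1+Q),\qquad \frac{Y_-}\ell=O(\lambda),\qquad \frac{|I|}\ell=\frac Q{1+Q}+O(\lambda).
\label{eq:Lambda}
\end{align}
By \eqref{eq:beta}, $\beta$ is the mean of $F$. Each of the two exterior regions contributes $O(\lambda M)$ to this mean, so
\begin{align}
\beta=\Big(\frac34\,\frac Q{1+Q}+O(\lambda)\Big)M.
\label{eq:beta:2}
\end{align}
In particular $|\beta|\leq\frac79M$, and comparison with the supersolution $\frac79M$ improves \eqref{eq:B2}. Since $M\leq\delta^{-5/2}$, we also have
\begin{align*}
\eps=\Lambda^3M^{-4}\leq C(M^{-4}+\delta^3M^{1/2})=o(1)M^{-1/2},
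\end{align*}
which improves \eqref{eq:B3}. Lastly, integrating $dt=\Lambda\,d\eta$ with the help of \eqref{eq:M} and \eqref{eq:Lambda}, we find
\begin{align}
t-T_*=(2+O(\lambda))\,\kappa\,\delta M^{1/2}+O(\lambda).
\label{eq:time}
\end{align}

\subsection{A rough derivative bound and a barrier}
We claim that
\begin{align}
|\partial_Y^nB|\leq C_nM^{1+n/2}\qquad\mbox{on } I_4,\quad n\geq0.
\label{eq:rough}
\end{align}
Given a point of $I_4$, follow the trajectory of $W$ through it backwards for a time $1/M$. During this time $|B|\leq2M$, by (i), \eqref{eq:B1}, and \eqref{eq:B2}. Hence $\mu$ changes by a bounded factor, and the trajectory stays at a distance at least $c\rho M^{3/2}$ from the plates. This distance is much larger than $(\mu/M)^{1/2}=\eps^{1/2}M^{3/2}$. In the frame of the trajectory, rescale time by $1/M$, space by $(\mu/M)^{1/2}$, and $B$ by $M$. Then \eqref{eq:B} becomes uniformly parabolic in a unit cylinder, with a drift that vanishes at the center and whose derivative is twice the real part of the solution. Interior estimates give $|\partial^n_YB|\leq C_nM(M/\mu)^{n/2}$. Since $\mu\geq c$ by \eqref{eq:Lambda}, the claim follows.

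The outflow \eqref{eq:collar} makes such polynomial bounds sufficient. For $2\leq j\leq5$, define
\begin{align*}
\Gamma_j=\sum_\pm\exp\Big(M^{1/4}\big(s_\pm-(j-\tfrac12)\rho\big)\Big).
\end{align*}
On $\partial I_j$ we have $\Gamma_j\geq\exp(\rho M^{1/4}/2)$, which exceeds any given power of $M$. On $I_{j-1}$ we have $\Gamma_j=O(M^{-\infty})$. Let $G$ be one of the two summands. Where $0\leq s_\pm\leq5\rho$, the bounds \eqref{eq:collar} and \eqref{eq:B3} give
\begin{align*}
\LL G\geq\big(c\lambda^{3/2}M^{5/4}-5\rho M^{5/4}-\eps M^{3/2}\big)G\geq\rho M^{5/4}G.
\end{align*}
On the rest of $I_5$, both $G$ and $\LL G$ are $O(M^{-\infty})$. Therefore
\begin{align}
\LL\Gamma_j\geq\rho M^{5/4}\Gamma_j-O(M^{-\infty})\qquad\mbox{on } I_5.
\label{eq:Gamma}
\end{align}

\subsection{Bound for the swirl}
Let $\Theta(t)=\exp(2\int_0^t\|a\|_{L^\infty})$. In the original variables we have $\Omega_t+w\Omega_z-\nu\Omega_{zz}=2a\Omega$, and $|w|\leq2z\|a\|_{L^\infty}$. By comparison on $0\leq z\leq1$,
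\begin{align*}
|\Omega|\leq C\,\Theta\exp\Big(\frac{z\Theta-z_0}\delta+\int_0^t\Theta^2\Big).
\end{align*}
For $t\geq t_1$ we have $\|a\|_{L^\infty}dt\leq2M\,d\eta$, so that $\Theta\leq C(t_1)M^5$. On $I_5$ we have $z/\delta\leq C(t_1)M^{3/2}$, by \eqref{eq:core:1} and \eqref{eq:left}. While $M\leq\delta^{-1/20}$, the time $t$ is bounded by \eqref{eq:time}, and the exponent above is at most $-z_0/(2\delta)$ on $I_5$. Thus $S=O(\delta^\infty)$ on $I_5$ during this stage.

For $M\geq\delta^{-1/20}$ we use $\LL|S|\leq2M|S|$. For any fixed $n$ and small $\delta$, \eqref{eq:M} and \eqref{eq:Gamma} give
\begin{align*}
(\LL-2M)(\Gamma_5+\delta^nM^3)\geq\tfrac12\delta^nM^4-O(M^{-\infty})\geq0\qquad\mbox{on } I_5.
\end{align*}
Hence $|S|\leq\Gamma_5+\delta^nM^3$ on $I_5$. We conclude that $S=O(\delta^\infty)$ on $I_4$ in both stages. Interpolating with \eqref{eq:rough}, we arrive at
\begin{align}
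|S|+|S_Y|+|S_{YY}|=O(\delta^\infty)\qquad\mbox{on } I_4.
\label{eq:S}
\end{align}
This improves the second part of \eqref{eq:B1}.

\subsection{Bound for $H$}
We first extend the bound on $h$ slightly beyond the core. By \eqref{eq:gh} and \eqref{eq:S}, we have $\LL|h|\leq2M|h|+O(\delta^\infty)$ on $I_4$. On each of the two collars $0\leq s_\pm\leq3\rho$, estimate \eqref{eq:collar} gives
\begin{align*}
\LL\big(M^{-2}e^{s_\pm/\rho}\big)\geq\big(c\lambda^{-1/2}-3-\eps\rho^{-2}\big)M^{-1}e^{s_\pm/\rho}\geq3M^{-1}e^{s_\pm/\rho}.
\end{align*}
Thus $C(\lambda M)^{-2}e^{s_\pm/\rho}+\Gamma_3$ is a supersolution for $|h|$ on the collar. It dominates $|h|$ at $\eta_1$ by (ii), at $s_\pm=0$ by \eqref{eq:B1}, and at $s_\pm=3\rho$ by \eqref{eq:rough}. This gives the first of the bounds
\begin{align}
|h|\leq C(\lambda M)^{-2},\qquad |g|\leq C(\lambda M)^{-1/2},\qquad F\geq\lambda M/2\qquad\mbox{on } I_2.
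\label{eq:I2}
\end{align}
The other two follow from \eqref{eq:g}, upon integrating from $Y_\pm$ over a length $2\lambda^2M^{3/2}$.

By \eqref{eq:B3}, \eqref{eq:S}, and \eqref{eq:I2}, on $I_2$ we have $|H|\leq C_\lambda$, and the right side of \eqref{eq:H} is bounded in modulus by $C_\lambda M^{1/2}$. Moreover,
\begin{align*}
|4\mu(g/F)\,\partial_Y\Gamma_2|\leq C_\lambda\eps M^{5/4}\Gamma_2,
\end{align*}
which is absorbed by \eqref{eq:Gamma}. The maximum principle for \eqref{eq:H} on $I_2$ yields
\begin{align*}
|H-H_1|\leq\sup_{I_2(\eta_1)}|H-H_1|+C_\lambda\int_{\eta_1}^\eta M^{1/2}\,d\eta+\Gamma_2 .
\end{align*}
The first term is $o(1)$ by (ii). The second is at most $C_\lambda M_1^{-1/2}$, and the third is $O(M^{-\infty})$ on $I$. Hence $H=H_1+o(1)$ on $I$, which improves the first part of \eqref{eq:B1}.

\subsection{Proof of Proposition~\ref{prop:main}}
All of \eqref{eq:B1}--\eqref{eq:B3} have been strictly improved. For fixed $\nu$, the quantities $t$, $\Lambda^{\pm1}$, $A=-\beta/\Lambda$, and $\|\zeta\|_{L^\infty}$ remain bounded, so the solution continues. The core continues by the implicit function theorem, since $g(Y_\pm)\neq0$ and $I_5\subset(0,\ell)$. By continuity, the argument can only stop when $M=\delta^{-5/2}$. \qed

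\section{Conclusion of the Proof of Theorem~\ref{thm:main}}
\label{sec:conclusion}

For $t<T_*$, the theorem follows from Proposition~\ref{prop:before}. By \eqref{eq:time}, the value $M=\delta^{-5/2}$ is reached at a time $t\geq c\,\delta^{-1/4}$. Hence, for small $\nu$, the solution exists on $[0,T]$, and the estimates of Section~\ref{sec:layer} hold on $[t_1,T]$.

Fix $\gamma>0$, let $T_*+\gamma\leq t\leq T$, and take $\lambda$ small in terms of $\gamma$ and $T$. Then \eqref{eq:time} gives $M\geq c\gamma^2\delta^{-2}$, so that $Q\geq1/\lambda$ for small $\nu$. From \eqref{eq:Lambda}--\eqref{eq:time} we obtain
\begin{align}
\frac{2\Lambda}M=t-T_*+O(\lambda(1+T)),\qquad \beta=\big(\tfrac34+O(\lambda)\big)M,\qquad \frac{|I|}\ell=1+O(\lambda).
\label{eq:late}
\end{align}
In particular, $|\zeta^\nu|\leq CM/\Lambda\leq C/\gamma$ everywhere.

Recall that $z=Y/\ell$. By \eqref{eq:core:2}, \eqref{eq:S}, and the H\"older continuity of $\CC$, we have
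\begin{align*}
B=\tfrac12M\big(\CC(z)+O(\lambda^{2/3})\big)
\end{align*}
on the core. The same formula holds on its right, where $|B|\leq2\lambda M$ and $1-z=O(\lambda)$. Inserting it into \eqref{eq:beta} and using \eqref{eq:late}, we arrive at
\begin{align*}
\zeta^\nu(z,t)=\frac{\CC(z)-3/2+O(\lambda^{2/3})}{t-T_*+O(\lambda(1+T))},\qquad C\lambda\leq z\leq1,
\end{align*}
for all sufficiently small $\nu$. Since $\lambda$ is arbitrarily small, this proves \eqref{eq:limit}. The convergence of $w$, and hence of $u^\nu$, follows from the uniform bound. \qed

\section{Proof of Theorem~\ref{thm:burst}}
\label{sec:burst}

We fix one sufficiently small $\lambda$, and a corresponding $t_1$. On $[0,t_1]$, the functions $\zeta^\nu$ are uniformly bounded. For $t\geq t_1$ we have $M-\beta\geq M/5$, so \eqref{eq:beta} and \eqref{eq:Lambda} give
\begin{align*}
\|\zeta^\nu(t)\|_{L^\infty}\asymp\frac M\Lambda\asymp\nu^{-1/3}\,\frac{Q^{2/3}}{1+Q}.
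\end{align*}
This proves the upper bound in \eqref{eq:burst}. Let $D_\nu$ be the interval of times $t$ at which $3\leq Q\leq4$. On $D_\nu$ we have $\|\zeta^\nu\|_{L^\infty}\asymp\nu^{-1/3}$. These intervals are bounded by \eqref{eq:time}, so the uniform bounds of Theorem~\ref{thm:main} force them to converge to $T_*$. The lower bound in \eqref{eq:burst} follows. By \eqref{eq:M}, the length of $D_\nu$ is comparable to $\Lambda/M\asymp\nu^{1/3}$.

We turn to \eqref{eq:anomaly}. While $Q\leq\lambda$, estimate \eqref{eq:beta:2} gives $|\beta|\leq K\lambda M$, with $K\geq 2$ independent of $\lambda$. By comparison, $|B|\leq K\lambda M$ on $[0,Y_-]$ during this stage. For $\lambda\leq Q\leq4$ we have $\eps\leq C_\lambda\delta^{8/3}$. We may therefore apply Lemma~\ref{lem:wall} from the time when $Q=\lambda$, with $r=C_\lambda\delta^{4/3}$.

Let $t\in D_\nu$. The point $x=9r$ lies on the left of the core, because $9r<5\rho$. There $|B|\leq(K\lambda+\frac1{10})M\leq M/4$, whereas $\beta\geq M/2$ by \eqref{eq:beta:2}. Thus $|\zeta^\nu|\geq c\,\nu^{-1/3}$ at this point, which lies at a height $z\leq C\nu^{2/3}$. Since $\zeta^\nu$ vanishes at the wall, the Cauchy-Schwarz inequality gives
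\begin{align*}
\nu\int_{D_\nu}\int_0^{C\nu^{2/3}}|\zeta^\nu_z|^2\,dz\,dt\geq c\,\nu\cdot\nu^{1/3}\cdot\frac{\nu^{-2/3}}{\nu^{2/3}}=c.
\end{align*}
It remains to note that $|\nabla u^\nu|^2\geq|x_h|^2|\zeta^\nu_z|^2$. \qed

\section{Proof of Theorem~\ref{thm:open}}
\label{sec:open}

In this section $B$ is the real solution of the Prandtl problem \eqref{eq:P}, and $M=\sup_Y B$. We give an open condition on $\Lambda$ which implies \eqref{eq:nondeg}. We then construct a function $\Lambda$ which satisfies it, and approximate this function by ones of the form \eqref{eq:Euler}.

\subsection{A criterion for non-degeneracy}
\begin{lemma}\label{lem:criterion}
Let $q_0>0$ and $\bar\eta=1+1/q_0$, and let $\Lambda$ be smooth and positive on $[0,\bar\eta]$, with $\Lambda(0)=1$ and $\Lambda'(0)=0$. Assume that
\begin{itemize}
\item[(a)] the solution of \eqref{eq:P} blows up at a time $\eta_*\in(1,\bar\eta)$;
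\item[(b)] $\{B(\cdot,1)\geq q_0\}$ is a compact interval of positive length, on which $h<0$;
\item[(c)] $\beta<q_0$ on $[1,\bar\eta]$.
\end{itemize}
Then, for each $\lambda\in(0,1)$ and $\eta$ near $\eta_*$, the set $\{B\geq\lambda M\}$ is an interval. The oscillation of $H=-B^2h$ on it tends to $0$ as $\eta\uparrow\eta_*$, and $H\asymp1$ at the maximum of $B$. Moreover, \emph{(a)--(c)} persist under small $C^\infty$ perturbations of $\Lambda$ in this class.
\end{lemma}

When $\Lambda=\Lambda^\E$, the conclusion gives a non-degenerate eruption, because $a^\PP=A^\E+B/\Lambda^\E$, with $A^\E$ and $(\Lambda^\E)^{\pm1}$ bounded.

We shall use the Sturm theorem of~\cite{Angenent88}. Consider a classical solution of a homogeneous linear, uniformly parabolic equation with smooth coefficients, on a bounded interval, which does not vanish at the endpoints. Its number of zeros is finite at positive times, is non-increasing, and drops strictly whenever a multiple zero occurs. The propagation of log-concavity by the maximum principle is also a classical idea, see~\cite{Korevaar83}.

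\begin{proof}
All bounds below hold on $[1,\eta_*)$, where \eqref{eq:P:basic} is available.

\emph{Step 1: bounds at the wall.} Since $\partial_Y(B^2-Wg)=-Wh$, at $Y=1$ we have
\begin{align*}
\partial_\eta B(1,\eta)=\beta^2-\int_0^1Wh\,dY+\mu h(1,\eta).
\end{align*}
The bound $|h|\leq C$ gives $|B|\leq C+|B(1,\eta)|$ on $[0,1]$. By Gr\"onwall's inequality, $B$ is bounded on $[0,1]$. Boundary Schauder estimates then bound $g$ and $h_Y$ at $Y=0$. Since $\LL g=0$, we get $|g|\leq C$ everywhere.

\emph{Step 2: continuity of $H$.} Choose a constant $C_0$ such that $\tilde B=B+C_0\geq1$. Let $\tilde H=-\tilde B^2h$ and $\tilde\LL=\LL+4\mu(g/\tilde B)\partial_Y$. The computation leading to \eqref{eq:H} gives
\begin{align*}
\tilde\LL\tilde H=V\tilde H,\qquad V=-2C_0B/\tilde B+6\mu g^2/\tilde B^2 .
\end{align*}
Since $g$ and $h$ are bounded, we have $V=O(1)$, $V_Y=O(\tilde B^{-2})$, and $\partial_Y(g/\tilde B)=O(1)$. Hence $|\tilde H|\leq C$ by the maximum principle, and
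\begin{align*}
\tilde\LL\tilde H_Y=(-2B+O(1))\tilde H_Y+O(\tilde B^{-2}),\qquad \tilde\LL\tilde B^{-2}=(-2B+O(1))\tilde B^{-2}.
\end{align*}
By Step 1, $\tilde H_Y$ is bounded at the wall. Comparison with $Ce^{C\eta}\tilde B^{-2}$ yields
\begin{align}
|\tilde H_Y|\leq C\tilde B^{-2}.
\label{eq:HY}
\end{align}

\emph{Step 3: log-concavity.} Let $q'=q^2$ with $q(1)=q_0$. By (a), $q$ is bounded up to $\eta_*$. The function $B-q$ solves $\LL(B-q)=(B+q)(B-q)$, and is negative at $Y=0$ and for large $Y$. It is positive somewhere at every time, since otherwise it would remain non-positive and $B$ would not blow up. At $\eta=1$ it has exactly two zeros, both simple. By the Sturm theorem, this remains true on $[1,\eta_*)$.

On the interval $\{B>q\}$, set $\vartheta=\log(B-q)$ and $R=-\vartheta_{YY}$. Then $R\to+\infty$ at both ends, and $R>0$ at $\eta=1$ by (b). Differentiating twice the identity $\LL\vartheta=B+q+\mu\vartheta_Y^2$, we find
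\begin{align*}
\LL R-2\mu\vartheta_YR_Y=-(3B+q)R-2\mu R^2+(B-q)\vartheta_Y^2 .
\end{align*}
Hence $R\geq R_0(\eta)$, where $R_0$ solves $R_0'=-(3M+q)R_0-2\mu R_0^2$ with $R_0(1)=\min R(\cdot,1)$. The function $R_0$ is positive and decreasing, so $R_0\geq c\exp(-3\int_1^\eta M)$. By \eqref{eq:P:basic} and $M\geq q_0$, we have $(\log M)'\geq M-C$. Therefore
\begin{align}
R\geq cM^{-3}\qquad\mbox{on }\{B>q\}.
\label{eq:R}
\end{align}

For $\eta$ near $\eta_*$, estimate \eqref{eq:R} shows that $\{B\geq\lambda M\}$ is an interval of length at most $C_\lambda M^{3/2}$. By \eqref{eq:HY}, the oscillation of $\tilde H$ on this interval is at most $C_\lambda M^{-1/2}$, and there $|H-\tilde H|\leq C_\lambda/M$. At the maximum of $B$ we have $C\geq\tilde H=\tilde B^2(M-q)R\geq c$.

\emph{Step 4: openness.} Conditions (b) and (c), and the inequality $\eta_*>1$, persist by continuous dependence. The constant in \eqref{eq:P:basic} is uniform under small perturbations of $\Lambda$. Choose a time before $\eta_*$ at which $M$ is so large that $M'\geq M^2-C$ forces blow-up strictly before $\bar\eta$. By continuous dependence, the perturbed solution has the same property.
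\end{proof}

\subsection{A Prandtl layer which blows up}
We prescribe $\beta$, and define $\Lambda=\exp(2\int_0^\eta\beta)$. In a first stage the wall creates a positive bump. In a second stage the diffusivity $\mu$ is made small before the bump can decay.

On $[0,1]$ let $\beta=\alpha\beta_1$, where $0\leq\beta_1\in C_c^\infty(0,1)$ has unit mass. As $\alpha\downarrow0$, the function $B/\alpha$ converges to the caloric lift of $\beta_1$, with its derivatives and with uniform exponential decay. At $\eta=1$ this lift equals
\begin{align*}
\int_0^1\frac{Y}{\sqrt{4\pi}\,(1-s)^{3/2}}\exp\Big(-\frac{Y^2}{4(1-s)}\Big)\beta_1(s)\,ds.
\end{align*}
It is close in $C^2$ to $(4\pi)^{-1/2}Ye^{-Y^2/4}$ if $\beta_1$ is supported near $0$. We may thus fix $\beta_1$ and $\alpha$ so that $B(\cdot,1)\geq0$ attains its maximum $M_0$ at a single point $Y_0>0$, where $h<0$. We then fix $q_0<M_0$ so close to $M_0$ that (b) holds.

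For $s=\eta-1\geq0$ we take
\begin{align*}
\beta=-\frac{|\log\tau|}{\tau}\,\beta_1(s/\tau),
\end{align*}
with $\tau$ small. Condition (c) holds. With constants independent of $\tau$, we have $\mu\leq C$ for all $s$, and $\mu\leq C\tau^6$ for $s\geq\tau$. We claim that (a) holds for small $\tau$. Suppose instead that the solution exists for all $s<1/q_0$.

We first show that the negative part $B_-$ is harmless. By the maximum principle, in any strip $[0,\infty)\times[1,\eta]$, every component of $\{B>0\}$ meets the initial line, and every component of $\{B<0\}$ meets the wall. These components cannot cross. Thus, at each time, no positive value of $B$ lies on the left of a negative one. In particular,
\begin{align}
W\leq0\qquad\mbox{on }\{B<0\}.
\label{eq:W:sign}
\end{align}
On this set $\LL B_-=-B_-^2$. Two comparisons, the second of which uses \eqref{eq:W:sign}, give
\begin{align*}
B_-\leq\frac{C|\log\tau|}{\tau+s},\qquad B_-\leq\frac{C|\log\tau|}{\tau}\exp\Big(-\frac Y{\sqrt\tau}+\frac1\tau\int_1^\eta\mu\Big).
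\end{align*}
Since $\int_1^{\bar\eta}\mu\leq C\tau$, a geometric mean of these bounds is
\begin{align*}
B_-\leq C|\log\tau|\,\tau^{-1/4}(\tau+s)^{-3/4}e^{-Y/(4\sqrt\tau)}.
\end{align*}
It follows that $\int_1^{\bar\eta}\int_0^\infty B_-\leq C\tau^{1/4}|\log\tau|$. Hence, for small $\tau$, the trajectory $X$ of $W$ which starts at $Y_0$ obeys $X\geq\frac34Y_0$, and
\begin{align}
B\geq-1\qquad\mbox{for } |x|\leq Y_0/2,\qquad\mbox{where } x=Y-X.
\label{eq:window}
\end{align}

We now construct a subsolution which blows up. Fix $f_0<M_0$ and $\gamma\in(0,1)$ with $(1-\gamma^2)f_0>q_0$. Fix $N_0$ so large that $N_0Y_0^2/4\geq f_0+1$, and $f_0-N_0x^2\leq B$ at $s=0$. Let $(f,N)$ solve
\begin{align*}
f'=(1-\gamma^2)f^2-2\mu N,\qquad N'=\big(4+2(1-\gamma)f\big)N,
\end{align*}
with initial values $(f_0,N_0)$. The ratio $Z=N/f^2$ satisfies
\begin{align*}
Z'/Z=4-\big(2\gamma(1-\gamma)-4\mu Z\big)f .
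\end{align*}
During $0\leq s\leq\tau$, the functions $f$ and $N$ change by $O(\tau)$. Afterwards $\mu\leq C\tau^6$, so a continuity argument gives $Z\leq C$ and $f'=(1-\gamma^2-O(\tau^6))f^2$. Thus, for small $\tau$, $f$ stays positive and blows up at a time $s<1/q_0$.

Let $\psi=f-Nx^2$. By \eqref{eq:window} we have $x(W-X')\geq-2x^2$ for $|x|\leq Y_0/2$. Therefore
\begin{align*}
\LL\psi\leq(1-\gamma^2)f^2-2(1-\gamma)fNx^2=\psi^2-(\gamma f-Nx^2)^2\leq\psi^2 .
\end{align*}
Both $N$ and $N/f$ are increasing, so $\psi\leq-1\leq B$ at $|x|=Y_0/2$. By comparison $M\geq f$, which is a contradiction. This proves (a).

\subsection{Realization by an Euler flow}
The function $\Lambda$ just constructed equals $1$ near $\eta=0$, and is constant for large $\eta$. Extend it evenly to $\RR$, and consider the normalized Poisson integrals
\begin{align*}
\Lambda_\eps(\eta)=\frac1{m_\eps}\int_\RR\frac{\eps\,\Lambda(s)}{\pi((s-\eta)^2+\eps^2)}\,ds,\qquad m_\eps=\int_\RR\frac{\eps\,\Lambda(s)}{\pi(s^2+\eps^2)}\,ds.
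\end{align*}
As $\eps\to0$, they converge to $\Lambda$ in $C^\infty[0,\bar\eta]$. We fix $\eps$ so that $\Lambda_\eps$ satisfies (a)--(c).

Let $s\colon(0,1)\to\RR$ be the inverse of the distribution function of the even probability density $\eps\Lambda(s)/(\pi m_\eps(s^2+\eps^2))$. Define
\begin{align*}
\zeta_1(\xi)=\frac1{s(\xi)+i\eps}.
\end{align*}
This function is smooth and bounded on $(0,1)$, and its real part is odd about $\xi=1/2$. Moreover,
\begin{align*}
|1-\eta\zeta_1|^{-2}=\frac{s^2+\eps^2}{(s-\eta)^2+\eps^2},\qquad\mbox{so that}\qquad \int_0^1\frac{d\xi}{|1-\eta\zeta_1|^2}=\Lambda_\eps(\eta).
\end{align*}
In particular, $|1-\eta\zeta_1|\geq c>0$ for $0\leq\eta\leq\bar\eta$.

Let $\chi\in C_c^\infty(0,1)$ be even about $1/2$, with $0\leq\chi\leq1$. The even extension of $\zeta_0=\chi\zeta_1$ about $z=1$ belongs to $\AAA$, and we still have $|1-\eta\zeta_0|\geq c$ for $0\leq\eta\leq\bar\eta$. As $\chi\uparrow1$, the corresponding function $\Lambda^\E$ in \eqref{eq:Euler} converges to $\Lambda_\eps$ in $C^\infty[0,\bar\eta]$, by dominated convergence. Hence $\Lambda^\E$ satisfies (a)--(c) for a suitable $\chi$. Near this datum, the map $\zeta_0\mapsto\Lambda^\E$ is continuous from the uniform norm to $C^\infty[0,\bar\eta]$. By Lemma~\ref{lem:criterion}, every element of $\AAA$ which is uniformly close to it has a non-degenerate eruption. \qed

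\end{document}
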